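\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\HH}{\mathcal H}
\newcommand{\V}{\mathcal V}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathsf M}
\newcommand{\lm}{\mathfrak m}
\newcommand{\lgg}{\mathfrak g}
\newcommand{\Diff}{\operatorname{Diff}(S^1)^{(\infty)}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Complete Rationality and Virasoro Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

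\begin{document}
\maketitle

\begin{abstract}
We prove that every completely rational M\"obius covariant net on $S^1$ is
diffeomorphism covariant. More generally, a M\"obius covariant net on the
two-dimensional cylinder carries two commuting Virasoro symmetries if it is
split and strongly additive, has finite two-interval index, and has a gap
above the vacuum. Its chiral algebras need not be rational. No pointlike
field is assumed: the symmetry is built from the modular theory of the
two-interval inclusion. As an application, a graded-local net with
completely rational even part and a global $\mathfrak{osp}(1|2)$
supersymmetry is superconformal.
\end{abstract}

\tableofcontents

\section{Introduction}

The aim of this article is to derive the infinite-dimensional symmetry of
two-dimensional conformal field theory from a completeness property of the
local observables.

A net of von Neumann algebras on $S^1$ can be conformally covariant in two
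senses. Covariance under the M\"obius group is encoded in the modular
structure of the vacuum \cite{BGL,GLW}. Covariance under all diffeomorphisms
amounts to the existence of a stress-energy tensor, and it has so far been
an additional axiom. Much depends on this axiom. Carpi, Hillier and Longo
\cite{CHL} regard a net as a noncommutative manifold, and their Dirac
operator is the zero mode of a super-Virasoro algebra which the net is
assumed to contain. The axiom is also the starting point of the proofs of
the split property \cite{MTW} and of the trace-class condition \cite{HT2},
and of the construction of a vertex operator algebra from a net \cite{HT1}.

Some M\"obius covariant nets have no stress-energy tensor. The nets
generated by derivatives of a current and the infinite tensor products are
examples \cite{GLW,CW}. It is therefore natural to ask which intrinsic
properties of the observables force one to exist. This is the conformal
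case of the quantum Noether problem of Doplicher and of Buchholz, Doplicher
and Longo \cite{Dop,BDL}. They showed that the split property yields local
implementations of global symmetries, but obtaining currents from them has
been possible only in models in which the fields are already known
\cite{Car}. The L\"uscher--Mack theorem does not help, since the
stress-energy tensor is part of its hypothesis.

None of the known counterexamples is \emph{completely rational} in the sense
of Kawahigashi, Longo and M\"uger \cite{KLM}, that is, split, strongly
additive and of finite two-interval index. These conditions refer only to
the relative position of the local algebras. We prove the following
(Corollary \ref{cor:chiral}):
\begin{center}
\emph{Every completely rational M\"obius covariant net on $S^1$\\
is diffeomorphism covariant.}
\end{center}
To our knowledge this was open even for holomorphic nets. It is a special
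case of our main result, Theorem \ref{th:main}, which concerns nets on the
two-dimensional cylinder. There, finiteness of the index does not require
the chiral algebras to be rational. Index one just means that Haag duality
holds for unions of two diamonds, the property which is expected to
correspond to modular invariance \cite{BCKLM}.

Let us describe the proof. Section \ref{sec:nets} fixes the setting. In
Section \ref{sec:flows} we cut a Cauchy circle into four arcs. A spatial
derivative attached to the two-interval inclusion implements the four
Bisognano--Wichmann flows simultaneously, with alternating signs. These
flows fit together to a $C^1$ piecewise M\"obius flow, and we show that the
vacuum is a smooth vector for its generator. In Section \ref{sec:vector} we
apply the generators to the vacuum. Locality and covariance force the
resulting vectors to have conformal weights $(2,0)$ and $(0,2)$, and this
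determines their norms. The norm formula shows that the implementation of
piecewise M\"obius maps is continuous in a Sobolev topology, and in Section
\ref{sec:diff} we extend it to all diffeomorphisms. In Section
\ref{sec:super} we return to the setting of \cite{CHL} and deduce
superconformal symmetry from global supersymmetry.

Several ingredients have predecessors. Schroer and Wiesbrock \cite{SW}
proposed that diffeomorphisms should have a modular origin. The same spatial
derivative, formed with other states, was computed by Kawahigashi and Longo
\cite{KL2} for nets already known to be diffeomorphism covariant. Piecewise
M\"obius vector fields were used by Carpi and Weiner \cite{CW} to prove that
the diffeomorphism symmetry is unique when it exists. Combinations of
modular Hamiltonians were proposed as Virasoro generators in the physics
paper \cite{KLLMS}. The analytic continuation in Lemma \ref{lem:moments} is
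inspired by the rotation averaging of \cite{MTW,HT2}. The versions in those
papers use the Virasoro algebra, which is not available here.

\section{M\"obius covariant nets}\label{sec:nets}

The groups $\M=\operatorname{PSL}(2,\R)^{(\infty)}\subset\Diff$ act on the
universal cover $\R$ of the circle. We write $r_\theta$ for translation by
$\theta$ and $\lm$ for the Lie algebra of M\"obius vector fields. A
\emph{projective coordinate} is an orientation preserving identification of
the circle with $\R\cup\{\infty\}$ in which $\M$ acts by fractional linear
maps. An \emph{interval} is a set $I=(a,b)$ with $0<b-a<2\pi$, and
$I'=(b,a+2\pi)$. The one-parameter subgroup $\delta_I(t)\in\M$ fixes $a$ and
$b$, with derivative $e^t$ at $a$ and $e^{-t}$ at $b$.

The cylinder is $\R^2/\mathbb Z(2\pi,2\pi)$, with light-ray coordinates
$z=(x,y)$. We write $z<z'$ if $x<x'$ and $y<y'$. A \emph{diamond} is a
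product of intervals $O=I\times J$. Its causal complement is
$O'=I'\times J'$, and we put $\Lambda_O(t)=(\delta_I(t),\delta_J(-t))$. The
diamond $(x,x')\times(y,y')$ is also denoted by $O(z,z')$.

\begin{definition}
A \emph{M\"obius covariant net} $\B$ on the cylinder is an isotonous map
$O\mapsto\B(O)$ from diamonds to von Neumann algebras on a separable Hilbert
space $\HH$, with the following properties.
\begin{itemize}
\item[$(A)$] \emph{Locality.} $\B(O')\subset\B(O)'$.
\item[$(B)$] \emph{Covariance.} There is a strongly continuous unitary
representation $U$ of $\M\times\M$ with $U(r_{2\pi},r_{2\pi})=1$ and
$U(g)\B(O)U(g)^*=\B(gO)$.
\item[$(C)$] \emph{Positive energy.}
$U(r_\theta,r_{\theta'})=e^{i(\theta L_0-\theta'\bar L_0)}$ with
$L_0,\bar L_0\ge0$.
\item[$(D)$] \emph{Vacuum.} The $U$-invariant vectors are the multiples of a
unit vector $\Omega$, which is cyclic for the net.
\end{itemize}
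The net is \emph{diffeomorphism covariant} if $U$ extends to a strongly
continuous projective representation of $\Diff\times\Diff$ such that
$U(\gamma)\B(O)U(\gamma)^*=\B(\gamma O)$, and $U(\gamma)$ commutes with
$\B(O)$ whenever $\gamma$ fixes $O$ pointwise.
\end{definition}

A local M\"obius covariant net $\A$ on $S^1$ is the special case
$\B(I\times J)=\A(I)$, $\bar L_0=0$.

Scalar products are linear in the second variable, and
$\omega=\ip{\Omega}{\cdot\,\Omega}$. We use the following standard
consequences of the definition \cite{BGL,KL1}.
\begin{itemize}
\item[$(1)$] Each $\B(O)$ is a factor for which $\Omega$ is cyclic and
separating. It is generated by the algebras $\B(O_0)$ with
$\overline{O_0}\subset O$.
\item[$(2)$] \emph{Haag duality.} $\B(O')=\B(O)'$.
\item[$(3)$] \emph{Bisognano--Wichmann property.} The modular group of
$(\B(O),\Omega)$ is $\Delta_O^{it}=U(\Lambda_O(-2\pi t))$. The modular
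conjugation $J_O$ implements on $U(\M\times\M)$ the reflection that
exchanges $O$ and $O'$.
\end{itemize}
Let $K(O)$ be the closure of $\B(O)_{\rm sa}\Omega$. It is the space of
fixed vectors of $J_O\Delta_O^{1/2}$. Its symplectic complement
$K(O)'=\{\xi:\operatorname{Im}\ip{\xi}{K(O)}=0\}$ equals $K(O')$.

A \emph{polygon} $\Gamma$ is a sequence of points $z_j=(x_j,y_j)$,
$j\in\mathbb Z$, with $z_j<z_{j+1}$ and $z_{j+n}=z_j+(2\pi,2\pi)$ for some
$n\ge3$. Its \emph{cells} are the diamonds $O_j=O(z_j,z_{j+1})$. A
\emph{refinement} is obtained by adding vertices. For a quadrilateral $E$
(that is, $n=4$), we write $E'$ for the same polygon with the labels shifted
by one, and
\[
\B(E)=\B(O_0)\vee\B(O_2),\qquad \B(E')=\B(O_1)\vee\B(O_3).
\]

\medskip
\noindent\textbf{Standing Assumption.} In Sections
\ref{sec:flows}--\ref{sec:diff} the net $\B$ has the following properties.
\begin{itemize}
\item[(S)] \emph{Split property.} For every $E$, the map $a\otimes b\mapsto ab$
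extends to an isomorphism $\B(O_0)\,\bar\otimes\,\B(O_2)\to\B(E)$.
\item[(A)] \emph{Strong additivity.}
$\B(O(z,z''))=\B(O(z,z'))\vee\B(O(z',z''))$ whenever
$z<z'<z''<z+(2\pi,2\pi)$.
\item[(F)] \emph{Finite index.} The indices $\mu_E=[\B(E')':\B(E)]$ are
bounded.
\item[(G)] \emph{Gap.} Zero is an isolated point of the spectrum of
$H=L_0+\bar L_0$.
\end{itemize}
For nets on $S^1$, condition (G) is automatic because $L_0$ has integer
spectrum. The other three conditions are complete rationality, and $\mu_E$
is then independent of $E$ \cite{KLM}. By (A), the cell algebras of any
polygon generate $B(\HH)$.

\section{Modular flows and piecewise M\"obius maps}\label{sec:flows}

\subsection*{Implementation on a polygon}

Let $G$ be the group of $C^1$ diffeomorphisms of $\R$ that commute with
$r_{2\pi}$ and coincide piecewise with elements of $\M$, with finitely many
break points modulo $2\pi$. Let $\lgg$ be the space of periodic $C^1$ vector
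fields that are piecewise in $\lm$. In a projective coordinate, the right
and left pieces of $f\in\lgg$ at a point $x_j$ differ by
$a_j(x-x_j)^2\partial_x$. We call $a_j$ the \emph{jump} of $f$ at $x_j$.

For a polygon $\Gamma$, let $G_\Gamma$ be the set of $\gamma\in G\times G$
that agree on each cell $O_j$ with some $g_j\in\M\times\M$. Define
$\lgg_\Gamma\subset\lgg\oplus\lgg$ likewise, with pieces
$f_j\in\lm\oplus\lm$. Near the identity, $G_\Gamma$ is a manifold with
tangent space $\lgg_\Gamma$. Indeed, $g_{j-1}^{-1}g_j$ lies in the
two-dimensional parabolic subgroup fixing $z_j$, and the only constraint is
that the product of these $n$ elements be $1$. This constraint is regular
because the fields $(x-x_j)^2\partial_x$ span $\lm$.

An operator $a$ is \emph{smooth} if $g\mapsto U(g)aU(g)^*$ is smooth in norm.
We then write $\partial_ma$ for its derivative along $m\in\lm\oplus\lm$. Note
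that $\omega\circ\partial_m=0$. By a \emph{test operator} in $O$ we mean a
smooth element of some $\B(O_0)$ with $\overline{O_0}\subset O$. The test
operators in $O$ generate $\B(O)$.

\begin{definition}
A unitary $W$ \emph{implements} $\gamma\in G_\Gamma$ \emph{on} $\Gamma$ if
$\Ad W=\Ad U(g_j)$ on $\B(O_j)$ for all $j$. A vector $\tau\perp\Omega$
\emph{represents} $f\in\lgg_\Gamma$ \emph{on} $\Gamma$ if
\begin{equation}\label{eq:rep}
i\big(\ip{\tau}{a\Omega}-\ip{a^*\Omega}{\tau}\big)
=\sum_{r=1}^k\omega\big(a_1\cdots(\partial_{f_{j(r)}}a_r)\cdots a_k\big)
\end{equation}
for every product $a=a_1\cdots a_k$ of test operators $a_r$ in cells
$O_{j(r)}$.
\end{definition}

By (A), an implementer is unique up to a phase, and implementing $\gamma$ on
$\Gamma$ is equivalent to implementing it on a refinement of $\Gamma$. If
$W_1$ implements $\gamma_1$ on $\Gamma$ and $W_2$ implements $\gamma_2$ on
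$\gamma_1\Gamma$, then $W_2W_1$ implements $\gamma_2\gamma_1$ on $\Gamma$.

\begin{lemma}\label{lem:rep}
\begin{itemize}
\item[$(1)$] At most one vector represents a given $f$ on $\Gamma$.
\item[$(2)$] Let $\gamma_s$ be a smooth curve in $G_\Gamma$ with
$\gamma_0=\id$ and tangent $f$, and let $W_s$ implement $\gamma_s$. Suppose
that, as $s\to0$, $W_s\to1$ strongly and the vectors
$\tau_s=(W_s\Omega-\Omega)/(is)$ stay bounded and converge weakly to
$\tau\perp\Omega$. Then $\tau$ represents $f$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) The difference $\tau$ of two such vectors satisfies
$\ip{\tau}{a\Omega}=\ip{a^*\Omega}{\tau}$ on a weakly dense $*$-subalgebra
of $B(\HH)$, hence for all $a\in B(\HH)$. Taking
$a=\ip{\Omega}{\cdot}\,\tau$ gives $\tau=0$.

(2) We have $W_s^*\Omega=\Omega-isW_s^*\tau_s$, and $W_s^*\tau_s\to\tau$
weakly. The two sides of \eqref{eq:rep} are then two expressions for the
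derivative of $\omega(W_saW_s^*)$ at $s=0$.
\end{proof}

\subsection*{The flow of a quadrilateral}

For a quadrilateral $E$, let $\beta_E(t)$ be the map equal to
$\Lambda_{O_j}((-1)^jt)$ on $O_j$. Its one-sided derivatives agree at each
vertex. So $\beta_E$ is a one-parameter subgroup of $G_E$, and we call its
generator $f_E\in\lgg_E$.

By (S), there is a faithful normal state $\psi_E=\omega\otimes\omega$ on
$\B(E)$. By (A), the inclusion $\B(E)\subset\B(E')'$ is irreducible, so by
(F) it has a unique faithful normal conditional expectation
$\varepsilon_E$. Consider Connes' spatial derivative \cite{Con}
\[
D_E=\frac{d(\psi_E\circ\varepsilon_E)}{d\psi_{E'}} .
\]
Then $\Ad D_E^{it}$ is the modular group of $\psi_E\circ\varepsilon_E$ on
$\B(E')'$, and it is the inverse modular group of $\psi_{E'}$ on $\B(E')$. By
Takesaki's theorem, the former restricts on $\B(E)$ to the modular group of
$\psi_E$. The Bisognano--Wichmann property now gives
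\begin{equation}\label{eq:impl}
D_E^{-it/2\pi}\ \text{ implements }\ \beta_E(t)\ \text{ on }\ E .
\end{equation}
The operator-valued weight dual to $\varepsilon_E$ is
$\mu_E\,\varepsilon_{E'}$ \cite{Kos}. Therefore
\begin{equation}\label{eq:kosaki}
D_E^{-1}=\mu_E\,D_{E'} .
\end{equation}

\begin{lemma}\label{lem:moments}
For every $k\in\mathbb N$, the norm $\|(\log D_E)^k\Omega\|$ is finite and
locally bounded as a function of the vertices of $E$.
\end{lemma}

\begin{proof}
Fix $E_0$, and enlarge its two odd cells slightly, keeping their closures
spacelike separated. By (S), the product vacuum state on the algebra
generated by the two enlarged diamonds is normal. The vector $\Omega$ is
cyclic and separating for this algebra. So the state is induced by a unit
vector $\xi$ in the natural cone of $\Omega$, and
$\alpha=\ip{\Omega}{\xi}>0$.

There is $\eta>0$ such that, for all $E$ near $E_0$, the time translates by
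$|\theta|\le\eta$ of the odd cells of $E$ lie in the enlarged diamonds. Since
$\omega$ is invariant, the vector $\xi_\theta=e^{i\theta H}\xi$ induces
$\psi_{E'}$ on $\B(E')$. Thus the canonical intertwiner $R$ from the GNS
space of $\psi_{E'}$ to $\HH$ defined by $\xi_\theta$ is an isometry. By the
definition of the spatial derivative,
\[
\|D_E^{1/2}\xi_\theta\|^2=\psi_E\circ\varepsilon_E(RR^*)\le1 .
\]
Let $p_s$ be the spectral projection of $\log D_E$ for $[s,\infty)$. The
function $w\mapsto p_se^{iwH}\xi$ is holomorphic in the upper half-plane and
continuous on its closure. Its norm is at most $1$ everywhere and at most
$e^{-s/2}$ on $[-\eta,\eta]$. For $v\ge\eta$, the harmonic measure of this
segment at $iv$ is $\frac2\pi\arctan(\eta/v)\ge\eta/(2v)$. The logarithm of
the norm is subharmonic, so
\[
\|p_se^{-vH}\xi\|\le e^{-s\eta/(4v)} .
\]
By (G), $\|e^{-vH}\xi-\alpha\Omega\|\le e^{-\kappa v}$ for some $\kappa>0$.
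Taking $v=\sqrt s$ gives
\[
\alpha\|p_s\Omega\|\le e^{-\kappa\sqrt s}+e^{-\eta\sqrt s/4},
\qquad s\ge\eta^2,
\]
uniformly for $E$ near $E_0$. This controls the upper tail of the spectral
measure of $\log D_E$ in the vacuum. By \eqref{eq:kosaki} and (F), the same
estimate for $E'$ controls the lower tail.
\end{proof}

We now put
\[
X_E=-\tfrac1{2\pi}\big(\log D_E-\ip{\Omega}{\log D_E\,\Omega}\big),
\qquad W_E(t)=e^{itX_E}.
\]
Then $X_E\Omega\perp\Omega$ and, locally uniformly in $E$,
\begin{equation}\label{eq:taylor}
W_E(t)\Omega=\Omega+itX_E\Omega+O(t^2).
\end{equation}
Applying \eqref{eq:impl} and \eqref{eq:taylor} to vectors $a\Omega$, with $a$
a test operator in a cell of $E_0$, we see that $W_E(t)\to1$ strongly as
$(E,t)\to(E_0,0)$. By Lemma \ref{lem:rep}(2), $X_E\Omega$ represents $f_E$.
For fixed test operators, the right side of \eqref{eq:rep} depends
continuously on $E$. Local boundedness and Lemma \ref{lem:rep}(1) therefore
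show that $E\mapsto X_E\Omega$ is weakly continuous.

\subsection*{Local generation}

Given a polygon, choose projective coordinates on the two light rays in
which its vertices are finite, with $x_1<\dots<x_n$ and $y_1<\dots<y_n$. Put
$P_j=(1,x_j,y_j,x_jy_j)\in\R^4$. We call the polygon \emph{generic} if
$n\ge5$ and the $P_j$ span $\R^4$. Every polygon has a generic refinement,
because the $P_j$ belonging to the points of an open set span $\R^4$.

\begin{lemma}\label{lem:span}
If $\Gamma$ is generic, then $\lgg_\Gamma$ is spanned by $\lm\oplus\lm$ and
the fields $f_E$, where $E$ runs over the quadrilaterals with vertices in
$\Gamma$.
\end{lemma}

\begin{proof}
Modulo $\lm\oplus\lm$, a field $f=(f^+,f^-)$ is determined by the vector
$(a^+_j,-a^-_j)_j\in\R^{2n}$ formed from its jumps. The jumps satisfy
$\sum_ja_j^+(x-x_j)^2=0$, and similarly in $y$. Equivalently, this vector
annihilates all infinitesimal M\"obius motions of the vertices.

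The dilation field of the arc from $x_i$ to $x_k$ is
$(x-x_i)(x_k-x)(x_k-x_i)^{-1}\partial_x$. Its contribution to the jumps at
$x_i$ and $x_k$ is the gradient of $\log|x_k-x_i|$. Put
$d_{ik}=(x_i-x_k)(y_i-y_k)$. If $E$ has vertices $i<j<k<l$, then the vector
belonging to $f_E$ is the gradient of
\[
\log\frac{d_{ij}\,d_{kl}}{d_{jk}\,d_{il}} .
\]
By duality, it suffices to show that an infinitesimal motion of the vertices
which preserves all these cross ratios is a M\"obius motion.

For such a motion, let $s_{ik}$ be the variation of $\log d_{ik}$. On five
vertices there are ten numbers $s_{ik}$ and five linear conditions. The
conditions are independent, since each involves exactly one diagonal of the
pentagon, and a different one in each case. So the solutions form a space of
dimension five, and they are exactly the arrays $s_{ik}=\rho_i+\rho_k$. Here
$\rho_i=(s_{ij}+s_{ik}-s_{jk})/2$. Any two such expressions for $\rho_i$
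involve at most five vertices. Hence $s_{ik}=\rho_i+\rho_k$ holds on all of
$\Gamma$.

Now $d_{ik}=(P_i,P_k)$ for a symmetric bilinear form of signature $(2,2)$.
The vectors $\dot P_j-\rho_jP_j$ preserve all the products $(P_i,P_k)$ to
first order. As the $P_j$ span $\R^4$, there is $A\in\mathfrak{so}(2,2)$ with
$\dot P_j=AP_j+\rho_jP_j$ for all $j$. Finally,
$\mathfrak{so}(2,2)=\lm\oplus\lm$ acts on the null lines by M\"obius vector
fields.
\end{proof}

\begin{proposition}\label{prop:local}
Every $f\in\lgg_\Gamma$ is represented on $\Gamma$ by a vector
$\tau_\Gamma(f)$. If $\gamma_s$ is a smooth curve in $G_\Gamma$ with
$\gamma_0=\id$ and tangent $f$, then for small $s$ it has implementers
$W_s$, with $W_s\to1$ strongly and
\begin{equation}\label{eq:deriv}
(W_s\Omega-\Omega)/(is)\longrightarrow\tau_\Gamma(f)
\end{equation}
boundedly and weakly. If $E\mapsto X_E\Omega$ is norm continuous, then
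\eqref{eq:deriv} holds in norm.
\end{proposition}

\begin{proof}
Let $\tilde\Gamma$ be a generic refinement of $\Gamma$. Choose $E_1,\dots,E_m$
with vertices in $\tilde\Gamma$ such that the $f_{E_k}$ form a basis of
$\lgg_{\tilde\Gamma}$ modulo $\lm\oplus\lm$. Given $g\in\M\times\M$ and
$t\in\R^m$, set
\[
\varphi_0=g,\qquad
\varphi_k=\beta_{\varphi_{k-1}E_k}(t_k)\circ\varphi_{k-1} .
\]
The map $(g,t)\mapsto\varphi_m$ takes values in $G_{\tilde\Gamma}$, and its
differential at $(\id,0)$ is invertible. So $\gamma_s=\varphi_m$ for smooth
functions $g(s)$ and $t(s)$. Put $E_k(s)=\varphi_{k-1}E_k$. The unitary
\[
W_s=W_{E_m(s)}(t_m(s))\cdots W_{E_1(s)}(t_1(s))\,U(g(s))
\]
implements $\gamma_s$ on $\tilde\Gamma$, hence on $\Gamma$. Each factor tends
strongly to $1$. Write $W_s\Omega-\Omega$ as a telescoping sum and use
\eqref{eq:taylor}. This gives \eqref{eq:deriv}, with limit
$\sum_kt_k'(0)X_{E_k}\Omega$, in the stated senses. The limit represents $f$
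by Lemma \ref{lem:rep}(2).
\end{proof}

By uniqueness, $\tau_\Gamma(f)$ is linear in $f$, is unchanged by refinement
of $\Gamma$, and satisfies
\begin{equation}\label{eq:cov}
U(g)\tau_\Gamma(f)=\tau_{g\Gamma}(g_*f),\qquad g\in\M\times\M .
\end{equation}

\section{The stress-energy vectors}\label{sec:vector}

Let $P^+$ and $P^-$ be the projections onto the vectors fixed by $U(1,\M)$
and by $U(\M,1)$, respectively. Then $P^+P^-$ is the projection onto
$\C\Omega$. Both projections commute with $U$ and with every $J_O$, so they
preserve every $K(O)$.

\begin{lemma}\label{lem:null}
Fix a point $x$ and an interval $J$. Then
$K_0=\bigcap_{I\ni x}K(I\times J)$ is contained in $P^-\HH$.
\end{lemma}

\begin{proof}
Let $I_+=(x,b)$ and $I_-=(b-2\pi,x)$. By covariance and continuity of $U$,
we have $K_0\subset K(I_\pm\times J)$. The modular groups of both of these
subspaces leave $K_0$ invariant. By the standard subspace version of
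Takesaki's theorem \cite[Sect.~2]{Lon}, both restrict, on the closed complex
span of $K_0$, to the modular group of $K_0$. Since
$\delta_{I_-}(t)=\delta_{I_+}(-t)$, it follows that $U(\delta_{I_+}(t),1)$
fixes $K_0$ pointwise. In a unitary representation of $\M$, a vector fixed
by the dilations is fixed by the whole group.
\end{proof}

On $P^+\HH\ominus\C\Omega$ the operator $L_0$ has integer spectrum. So
$U(\cdot,1)$ is there a direct sum of irreducible representations with
lowest weights $d\in\{1,2,\dots\}$. We choose the summands to be invariant
under the modular conjugations, by taking lowest weight vectors fixed by
$J_{(0,\pi)\times J}$. In a projective coordinate, a summand of weight $d$ is
the space of holomorphic differentials $F(w)\,dw^d$ on the lower half-plane
with $\int|F|^2|\operatorname{Im}w|^{2d-2}\,d^2w<\infty$. Its elements satisfy
\begin{equation}\label{eq:growth}
|F(w)|\le C\,|\operatorname{Im}w|^{-d}.
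\end{equation}

\begin{lemma}\label{lem:model}
The identifications can be chosen so that, for $\xi\in K(I\times J)'$, every
component $F$ of $P^+\xi$ continues holomorphically across $I$, with
$F(\bar w)=\overline{F(w)}$. The same holds for $P^-\xi$ and $J$.
\end{lemma}

\begin{proof}
By covariance we may take $I=(-\infty,0)$. Then $F$ is a fixed vector of
$J_O\Delta_O^{1/2}$ for $O=(I\times J)'$. We have
$\Delta_O^{it}F(w)=e^{2\pi dt}F(e^{2\pi t}w)$. So $F$ continues across $I$ to
the upper half-plane, and $\Delta_O^{1/2}F(w)=(-1)^dF(e^{-i\pi}w)$. By
Schur's lemma, we can choose the phase of the identification so that
$J_OF(w)=(-1)^d\overline{F(-\bar w)}$. The equation
$\Delta_O^{1/2}F=J_OF$ is then the stated symmetry.
\end{proof}

\begin{theorem}\label{th:vector}
There are linear maps $\tau^\pm:\lgg\to P^\pm\HH\ominus\C\Omega$ and
constants $\kappa^\pm\ge0$ such that
\[
\tau_\Gamma(f^+,f^-)=\tau^+(f^+)+\tau^-(f^-)
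\]
for every polygon $\Gamma$ and every $(f^+,f^-)\in\lgg_\Gamma$, and
\begin{equation}\label{eq:norm}
\|\tau^\pm(f)\|^2=\kappa^\pm\sum_{n\ge2}(n^3-n)\,|\hat f_n|^2 .
\end{equation}
Here the $\hat f_n$ are the Fourier coefficients of $f$ in the angle
variable.
\end{theorem}

\begin{proof}
By linearity and symmetry it suffices to consider fields $(f,0)$. We write
$\tau_\Gamma(f)$ for $\tau_\Gamma(f,0)$. Since $\omega\circ\partial_m=0$,
equation \eqref{eq:rep} gives
\begin{equation}\label{eq:loc}
\tau_\Gamma(f)\in K(O_j)'\quad\text{for every cell }O_j .
\end{equation}

(1) \emph{Dependence on the polygon.} Let $\Gamma_1$ be obtained from
$\Gamma$ by moving only the coordinate $y_0$. Let $J$ be an interval that
contains both values of $y_0$ and has closure in $(y_{-1},y_1)$. Let
$I\ni x_0$ be small. The vertices $z_1,\dots,z_{n-1}$ subdivide
$(I\times J)'$ into diamonds, each of which lies in a cell of both polygons.
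By \eqref{eq:rep} and (A),
\[
\tau_\Gamma(f)-\tau_{\Gamma_1}(f)\in K((I\times J)')'=K(I\times J).
\]
By Lemma \ref{lem:null}, this difference lies in $P^-\HH$. Any two polygons
have refinements with the same $x$-coordinates, and these refinements are
joined by finitely many moves of this kind. Hence
\[
\tau^+(f):=(1-P^-)\tau_\Gamma(f)
\]
does not depend on $\Gamma$. By \eqref{eq:cov} it is fixed by $U(1,\M)$. So
it lies in $P^+\HH\ominus\C\Omega$, and it is covariant under $U(\M,1)$.

(2) \emph{The vector $\zeta=P^-\tau_\Gamma(f)$ vanishes.} By \eqref{eq:loc}
and Lemma \ref{lem:model}, the components of $\zeta$ continue across each
arc $(y_j,y_{j+1})$. Consider now a vertex $z_j$. Let $g\in\M$ be a dilation
fixing $x_j$ with $g'(x_j)=2$. Then $f-2g_*f$ has no jump at $x_j$. The
polygons $\Gamma$ and $(g,1)\Gamma$ both have the vertex $z_j$. For a small
diamond $O\ni z_j$, equation \eqref{eq:rep} and (A) therefore give
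\[
\tau_\Gamma(f)-2\tau_{(g,1)\Gamma}(g_*f)\in K(O)' .
\]
By \eqref{eq:cov}, $P^-$ maps this vector to $-\zeta$. So the components of
$\zeta$ also continue across $y_j$. They are thus holomorphic
$d$-differentials on the Riemann sphere with $d\ge1$, and they vanish. Since
$\zeta\perp\Omega$, we get $\zeta=0$.

(3) \emph{Only weight two occurs.} Fix a summand of weight $d$, and let
$F_f$ be the component of $\tau^+(f)$ in it. By \eqref{eq:loc} and Lemma
\ref{lem:model}, $F_f\,dw^d$ is holomorphic on the sphere outside the points
where $f$ has a nonzero jump.

The singularities are poles. To see this at $w=0$, note that by
\eqref{eq:growth} the function $(w-r^2/w)^dF_f(w)$ is bounded on $|w|=r$,
uniformly for small $r$. Its Laurent coefficient of order $k<0$ is therefore
$O(r^{-k})$. This coefficient is a polynomial in $r^2$, whose constant term
is the coefficient of order $k-d$ of $F_f$. So the latter vanishes.

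By linearity, the principal part of $F_f$ at $0$ equals the jump of $f$ at
$0$ times a fixed principal part $\Pi$. The dilation $x\mapsto\lambda x$
multiplies the jump by $\lambda^{-1}$ and multiplies $w^{-k}dw^d$ by
$\lambda^{k-d}$. Hence $\Pi=bw^{1-d}$ for some constant $b$, and $\Pi=0$ if
$d=1$. The parabolic elements fixing $0$ preserve the jump. They send
$w^{1-d}dw^d$ to $w^{1-d}(1-aw)^{-d-1}dw^d$ with $a\in\R$, which has a
different principal part if $d\ge3$ and $a\neq0$. So $\Pi=0$ unless $d=2$. By
covariance, $F_f$ has no poles for $d\ne2$, and therefore $F_f=0$.

(4) \emph{The norm.} Let $d=2$, and suppose that $\infty$ is not a break
point of $f$. Integrating by parts three times, we find
\[
F_f(w)=b\sum_j\frac{a_j}{w-x_j}
=b'\int_\R\frac{f(x)\,dx}{(x-w)^4},
\]
with $b'$ independent of $f$. The last integral is M\"obius covariant, so it
can be evaluated in the disc picture. There the coefficient of $w^{n-2}$ is a
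fixed multiple of $(n^3-n)\hat f_{\pm n}$. The monomials $w^{n-2}$ are
orthogonal, with squared norms proportional to $(n^3-n)^{-1}$. Summing over
all summands of weight two gives \eqref{eq:norm}. The constant $\kappa^+$ is
finite because the vectors $\tau^+(f)$ lie in $\HH$.
\end{proof}

In particular $\|\tau^\pm(f)\|\le C\|f\|_{H^2(S^1)}$. The field $f_E$ depends
continuously on $E$ in the Sobolev space $H^2$. So $E\mapsto X_E\Omega$ is
norm continuous, and \eqref{eq:deriv} holds in norm.

\section{Diffeomorphism covariance}\label{sec:diff}

Let $G_1$ be the set of those $\gamma\in G$ for which there is a unitary
$W_\gamma$ with
\begin{equation}\label{eq:chiral}
\Ad W_\gamma=\Ad U(g,1)\ \text{ on }\B(I\times J)\text{ for all }J,
\quad\text{whenever }g\in\M,\ \gamma|_I=g|_I .
\end{equation}
By (A), $G_1$ is a group containing $\M$, the map $\gamma\mapsto W_\gamma$ is
a projective representation extending $U(\cdot,1)$, and
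\begin{equation}\label{eq:geom}
W_\gamma\B(I\times J)W_\gamma^*=\B(\gamma I\times J)
\quad\text{for all }I,J .
\end{equation}
For a unitary $W$ put $\ell(W)=\min_{|\lambda|=1}\|W\Omega-\lambda\Omega\|$.
This function is subadditive, and $\ell(W^*)=\ell(W)$.

\begin{proposition}\label{prop:path}
Let $\gamma_s$, $s\in[0,1]$, be a path in $G$ with $\gamma_0=\id$, whose
break points lie in a fixed finite set modulo $2\pi$ and whose pieces depend
smoothly on $s$. Put $f_s=\dot\gamma_s\circ\gamma_s^{-1}$. Then
$\gamma_1\in G_1$ and
\begin{equation}\label{eq:length}
\ell(W_{\gamma_1})\le\int_0^1\|\tau^+(f_s)\|\,ds .
\end{equation}
\end{proposition}

\begin{proof}
Let $\Gamma$ be a polygon whose $x$-coordinates include the break points.
For fixed $s$, the curve $h\mapsto(\gamma_{s+h}\gamma_s^{-1},1)$ lies in
$G_{(\gamma_s,1)\Gamma}$. By Proposition \ref{prop:local} and Theorem
\ref{th:vector}, it has implementers $R_h$ for small $h$, and
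\begin{equation}\label{eq:R}
R_h^*\Omega=\Omega-ih\,\tau^+(f_s)+o(h).
\end{equation}
Hence the set of $s$ for which $(\gamma_s,1)$ has an implementer
$W^\Gamma_s$ on $\Gamma$ is open and closed, and so it is $[0,1]$. Moreover
\[
|\ell(W^\Gamma_{s+h})-\ell(W^\Gamma_s)|\le\ell(R_h)
\le|h|\,\|\tau^+(f_s)\|+o(h).
\]
Since $s\mapsto\|\tau^+(f_s)\|$ is continuous, \eqref{eq:length} holds for
$W_1^\Gamma$.

It remains to show that $W^\Gamma_s$ is independent of $\Gamma$ up to a
phase. This gives \eqref{eq:chiral}, because every diamond $I\times J$
occurring there is subdivided into cells of one of these polygons. It
suffices to compare $\Gamma$ with a polygon $\Gamma_1$ in which only $y_0$
has been moved. Choose $J$ as in step (1) of the proof of Theorem
\ref{th:vector}, and put $V_s=W_s^{\Gamma_1}(W_s^\Gamma)^*$. For every small
$I\ni\gamma_s(x_0)$, the unitary $V_s$ commutes with $\B((I\times J)')$, so
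it lies in $\B(I\times J)$. Lemma \ref{lem:null}, applied to the real and
imaginary parts of $V_s$, shows that $V_s\Omega$ and $V_s^*\Omega$ lie in
$P^-\HH$. They are therefore orthogonal to $\tau^+(f_s)$.

Up to a phase we have $V_{s+h}=R_{1,h}V_sR_h^*$, where $R_{1,h}$ is the
increment on $(\gamma_s,1)\Gamma_1$. Both increments satisfy \eqref{eq:R}
with the same vector $\tau^+(f_s)$. Hence
\[
|\omega(V_{s+h})|=|\ip{R_{1,h}^*\Omega}{V_sR_h^*\Omega}|
=|\omega(V_s)|+o(h).
\]
So $|\omega(V_s)|=|\omega(V_0)|=1$. As $\Omega$ is separating for
$\B(I\times J)$, the unitary $V_s$ is a scalar.
\end{proof}

Let $\mathcal D$ be the group of orientation preserving diffeomorphisms
$\gamma$ of $\R$ such that $\gamma-\id$ is $2\pi$-periodic and of Sobolev
class $H^2$. It is a topological group in the $H^2$ topology \cite{IKT}, and
it contains $G$ and $\Diff$.

Fix a projective coordinate. Let $u$ be a continuous positive function on
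$\R$ that equals $1$ outside $[-3,3]$, and put
\[
\gamma_u(x)=-3+\int_{-3}^xu(t)^{-2}\,dt .
\]
This map is the identity for $x\le-3$ and a translation for $x\ge3$. We lift
it to the universal cover so that it fixes the points above $(-\infty,-3]$.
The map $\gamma_u$ is M\"obius wherever $u$ is affine, and it is $C^1$ at
$\infty$. So $\gamma_u\in G$ whenever $u$ is piecewise linear. In that case,
Proposition \ref{prop:path} applies to the path $\gamma_{u_s}$ with
$u_s=1+s(u-1)$, and it gives $\gamma_u\in G_1$.

\begin{proposition}\label{prop:cont}
The projective representation $W$ of $G_1$ is strongly continuous for the
topology of $\mathcal D$. The closure of $G_1$ in $\mathcal D$ contains
$\Diff$.
\end{proposition}

\begin{proof}
Along the path $\gamma_{u_s}$, direct differentiation gives
\[
f_s'\circ\gamma_{u_s}=-2(u-1)/u_s,\qquad f_s''\circ\gamma_{u_s}=-2u' .
\]
If $\|u-1\|_{H^1}$ is small, then $f_s$ vanishes for $x\le-3$ and is constant
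for $x\ge4$, and $\|f_s\|_{H^2(S^1)}\le C\|u-1\|_{H^1}$. By \eqref{eq:norm}
and \eqref{eq:length},
\[
\ell(W_{\gamma_u})\le C'\|u-1\|_{H^1}.
\]
By \eqref{eq:chiral}, all the $W_{\gamma_u}$ commute with the algebra of one
fixed diamond, and $\Omega$ is cyclic for that algebra. So, with suitable
phases, $W_{\gamma_u}\to1$ strongly as $u\to1$ in $H^1$.

Now let $\gamma\in G_1$ tend to the identity in $\mathcal D$. On $[-2,2]$ the
function $u=(\gamma')^{-1/2}$ is piecewise linear, and it tends to $1$ in
$H^1$. Extend it piecewise linearly to $[-3,3]$, with $u(\pm3)=1$ and with
one further node at each of the points $\pm5/2$. Choose the values at these
two nodes so that $\gamma_u(-2)=\gamma(-2)$ and $\gamma_u(3)=3$. By the
implicit function theorem this is possible, with values tending to $1$.

Then $\gamma_u=\gamma$ on $[-2,2]$, and $\gamma_u\to\id$ in $\mathcal D$. So
$\gamma_u^{-1}\gamma\to\id$ as well. This second factor is the identity on
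$[-2,2]$. In the coordinate $-1/x$ it is therefore of the form $\gamma_v$,
with $v\to1$ in $H^1$. Hence
$W_\gamma=W_{\gamma_u}W_{\gamma_u^{-1}\gamma}\to1$ up to phases. This proves
continuity.

A smooth diffeomorphism supported in an interval is, in a suitable
coordinate, of the form $\gamma_u$ with $u$ smooth. The piecewise linear
interpolations $u_k$ of $u$ converge to $u$ in $H^1$, so
$\gamma_{u_k}\to\gamma_u$ in $\mathcal D$. Such diffeomorphisms generate
$\Diff$.
\end{proof}

\begin{theorem}\label{th:main}
Let $\B$ be a M\"obius covariant net on the cylinder that satisfies
{\rm(S), (A), (F)} and {\rm(G)}. Then $\B$ is diffeomorphism covariant.
\end{theorem}

\begin{proof}
The projective unitary group of $\HH$ is Polish, hence complete in its
two-sided uniformity. By Proposition \ref{prop:cont}, $W$ extends
continuously to the closure of $G_1$. Restricting this extension, we obtain
a strongly continuous projective representation $U^+$ of $\Diff$ that
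extends $U(\cdot,1)$.

Let $\gamma\in\Diff$ and $\overline{I_0}\subset I$. Passing to the limit in
\eqref{eq:geom} gives
$U^+(\gamma)\B(I_0\times J)U^+(\gamma)^*\subset\B(\gamma I\times J)$. We let
$I_0$ increase to $I$ and apply the same argument to $\gamma^{-1}$. This
gives
\[
U^+(\gamma)\B(I\times J)U^+(\gamma)^*=\B(\gamma I\times J).
\]
Suppose that $\gamma$ fixes $I$ pointwise. Choose the coordinate so that
$I_0\subset(-\infty,-3)$ and the complement of $I$ lies in $[-3,3]$. The
approximants $\gamma_{u_k}$ then fix $I_0$ pointwise, so $U^+(\gamma)$
commutes with $\B(I_0\times J)$. Letting $I_0$ increase to $I$, we conclude
that $U^+(\gamma)$ commutes with $\B(I\times J)$ for every $J$.

Exchanging the two light rays gives a representation $U^-$ that extends
$U(1,\cdot)$ and has the corresponding properties. If $\gamma^+$ fixes $I$
pointwise and $\gamma^-$ fixes $J$ pointwise, then
\[
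U^+(\gamma^+)\in\B(I\times J')',\qquad
U^-(\gamma^-)\in\B(I'\times J)'=\B(I\times J').
\]
These operators commute, and such elements generate the two groups. So
$U(\gamma^+,\gamma^-)=U^+(\gamma^+)U^-(\gamma^-)$ is the required
representation.
\end{proof}

\begin{corollary}\label{cor:chiral}
Every completely rational M\"obius covariant net on $S^1$ is diffeomorphism
covariant.
\end{corollary}

\begin{proof}
Apply Theorem \ref{th:main} to $\B(I\times J)=\A(I)$. The representation
$U^+$ factors through $\operatorname{Diff}(S^1)$, because $U(r_{2\pi},1)=1$.
\end{proof}

Diffeomorphism covariant nets on $S^1$ are split \cite{MTW}. So for strongly
additive M\"obius covariant nets on $S^1$ with bounded two-interval index,
\emph{the split property is equivalent to diffeomorphism covariance}.
Combining Corollary \ref{cor:chiral} with \cite{HT2} and \cite{HT1}, we also
see that a completely rational M\"obius covariant net satisfies the
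trace-class condition and is the net of a unitary vertex operator algebra.

\begin{remark}
The split property cannot be omitted. An infinite tensor product of
nontrivial holomorphic nets satisfies (A), (G) and $\mu_E=1$, but it is not
diffeomorphism covariant \cite{CW}. Nor is the split property enough by
itself, as the derivatives of a current show \cite{GLW,CW}. We do not know
whether (F) can be omitted when (S) and (A) hold, or whether (G) is needed
on the cylinder. Condition (G) was used only in Lemma \ref{lem:moments}.
\end{remark}

\section{Superconformal nets}\label{sec:super}

Let $\A$ be a graded-local M\"obius covariant net on $S^1$. This means that
$\A$ satisfies all the axioms of \cite[Def.~2.1]{CHL}, except possibly
diffeomorphism covariance. Let $\A^\gamma$ be its even subnet, let
$\HH^\infty$ be the space of smooth vectors for $L_0$, and let
$\mathcal I_\R$ be the set of intervals of $S^1$ whose closure does not
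contain $-1$. In this section all brackets are graded.

\begin{definition}
The net $\A$ is \emph{globally supersymmetric} if there are odd operators
$Q_\pm:\HH^\infty\to\HH^\infty$ with the following properties.
\begin{itemize}
\item[$(1)$] $Q_+\subset Q_-^*$, and $Q_\pm$ and $L_0,L_{\pm1}$ satisfy the
relations of $\mathfrak{osp}(1|2)$:
\[
Q_\pm^2=L_{\pm1},\quad [Q_+,Q_-]=2L_0,\quad
[L_0,Q_\pm]=\mp\tfrac12Q_\pm,\quad [L_{\pm1},Q_\mp]=\pm Q_\pm .
\]
\item[$(2)$] For each $I\in\mathcal I_\R$ there is a weakly dense graded
$*$-subalgebra $\mathfrak A(I)\subset\A(I)$ preserving $\HH^\infty$, such
that $[Q_\pm,a]$ extends to an element of $\A(I)$ for all
$a\in\mathfrak A(I)$.
\end{itemize}
\end{definition}

\begin{theorem}\label{th:super}
If $\A^\gamma$ is completely rational, then $\A$ is diffeomorphism
covariant. If in addition $\A$ is globally supersymmetric, then $\A$ is
superconformal in the sense of \cite{CHL}, and $Q_\pm=G_{\pm1/2}$.
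\end{theorem}

\begin{proof}
(1) \emph{Diffeomorphism covariance.} By Corollary \ref{cor:chiral},
$\A^\gamma$ is diffeomorphism covariant. Its representation on $\HH$
therefore carries a projective representation of $\Diff$, in which the
diffeomorphisms supported in $I$ act by unitaries of $\A^\gamma(I)$
\cite{DFK,Hen}. On $\M$ this representation agrees with the given one.
Indeed, both induce the same automorphisms of $\A^\gamma$, the commutant of
$\A^\gamma$ is spanned by $1$ and the grading, and $\M$ is perfect.

A diffeomorphism supported in $I$ acts trivially on $\A(I')$, by graded
locality. Given $\overline{I_0}\subset I$, any diffeomorphism $\varphi$
agrees near $\overline{I_0}$ with $g\varphi_1$, where $g\in\M$,
$gI=\varphi I$, and $\varphi_1$ is supported in $I$. Hence $\varphi$ maps
$\A(I_0)$ into $\A(\varphi I)$, and covariance follows.

(2) \emph{An algebra of local fields.} Let $T(w)=\sum L_nw^{-n-2}$ be the
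resulting Virasoro field, with central charge $c$. Consider the fields
$\Phi(w)=\sum\Phi_{(n)}w^{-n-1}$ on the finite-energy vectors that have
definite parity and satisfy the following conditions:
\begin{itemize}
\item[-] $\Phi$ and its adjoint obey polynomial energy bounds;
\item[-] $[L_{-1},\Phi]=\partial\Phi$ and $[L_0,\Phi]=w\partial\Phi+d\Phi$
for some weight $d$;
\item[-] the smeared field $\Phi(f)$ graded-commutes with $\mathfrak A(J)$
whenever $f$ is supported in $I$ and $I,J\in\mathcal I_\R$ are disjoint.
\end{itemize}
Let $\V$ be their linear span. By strong additivity of $\A^\gamma$ and graded
Haag duality, the closure of such a $\Phi(f)$ is affiliated with $\A(I)$.
Hence two such fields with disjoint supports graded-commute on $\HH^\infty$.
With rotation covariance and the energy bounds, this gives locality in the
sense of vertex algebras, cf.\ \cite[App.~A]{CKLW}.

For $j\ge0$, a smeared product $\Phi_{(j)}\Phi'$ is a finite sum of brackets
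of smeared fields with slightly larger supports. So $\V$ is closed under
these products and under $\partial$, and it is a Lie conformal superalgebra
\cite{Kac}. The map $\Phi\mapsto\Phi_{(-1)}\Omega$ is injective, by the
Reeh--Schlieder property. Therefore $\V$ has no negative weights, its weight
zero part consists of the scalars, and $\partial$ is injective in positive
weights.

(3) \emph{The supercurrent.} We have $T\in\V$. The field $\Psi=[Q_-,T]$ also
lies in $\V$, and it has weight $5/2$. The energy bounds follow from
$[Q_+,Q_-]=2L_0$, and relative locality follows from the Jacobi identity and
condition (2) of the definition. The modes $\Psi_{(n+1)}=[Q_-,L_n]$ satisfy
\[
\Psi_{(0)}=0,\qquad\Psi_{(1)}=-\tfrac12Q_-,\qquad\Psi_{(2)}=-Q_+ .
\]
Thus $\Psi_{(1)}T=-\frac12\Psi$. On the other hand, skew-symmetry gives
$\Psi_{(1)}T\equiv T_{(1)}\Psi=\frac52\Psi$ modulo $\partial\V$. Hence
$\Psi=\frac12\partial G$ for an odd field $G\in\V$ of weight $3/2$. Comparing
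modes, we find $G_{(0)}=Q_-$ and $G_{(1)}=Q_+$.

Skew-symmetry now gives
\[
\tfrac12\partial G=G_{(0)}T
=\tfrac12\partial G-\tfrac12\partial^2(T_{(2)}G),
\]
so $G$ is primary. Next,
\[
\partial(G_{(0)}G)=2[Q_-,\Psi]=2[L_{-1},T]=2\partial T,
\]
so $G_{(0)}G=2T$. The product $G_{(2)}G$ is a scalar, and skew-symmetry gives
$G_{(1)}G=0$. The Jacobi identity fixes the scalar to be $2c/3$. So the $L_n$
and $G_r=G_{(r+1/2)}$ satisfy the Neveu--Schwarz relations with central
charge $c$. The equality $G_r^*=G_{-r}$ on finite-energy vectors follows from
the case $r=\pm\frac12$, by taking brackets with the $L_n$.

The smeared fields $T(f)$ and $G(f)$ with real $f$ are essentially
self-adjoint \cite[Sect.~6]{CKL}. By step (2) they are affiliated with the
corresponding local algebras. They therefore generate a copy of the
super-Virasoro net inside $\A$, and this subnet contains the local
diffeomorphisms.
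\end{proof}

For such nets, then, the Dirac operator $G_0$ used in \cite{CHL} in Ramond
representations does not have to be postulated. It is obtained from the
local algebras, the vacuum and the global supercharges.

\begin{thebibliography}{99}

\bibitem{BCKLM} V. Benedetti, H. Casini, Y. Kawahigashi, R. Longo,
J. M. Mag\'an. Modular invariance as completeness. Phys. Rev. D 110 (2024).

\bibitem{BGL} R. Brunetti, D. Guido, R. Longo. Modular structure and duality
in conformal quantum field theory. Commun. Math. Phys. 156 (1993), 201--219.

\bibitem{BDL} D. Buchholz, S. Doplicher, R. Longo. On Noether's theorem in
quantum field theory. Ann. Phys. 170 (1986), 1--17.

\bibitem{Car} S. Carpi. Quantum Noether's theorem and conformal field
theory: a study of some models. Rev. Math. Phys. 11 (1999), 519--532.

\bibitem{CHL} S. Carpi, R. Hillier, R. Longo. Superconformal nets and
noncommutative geometry. J. Noncommut. Geom. 9 (2015); arXiv:1304.4062.

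\bibitem{CKL} S. Carpi, Y. Kawahigashi, R. Longo. Structure and
classification of superconformal nets. Ann. Henri Poincar\'e 9 (2008),
1069--1121.

\bibitem{CKLW} S. Carpi, Y. Kawahigashi, R. Longo, M. Weiner. From vertex
operator algebras to conformal nets and back. Mem. Amer. Math. Soc. 254
(2018).

\bibitem{CW} S. Carpi, M. Weiner. On the uniqueness of diffeomorphism
symmetry in conformal field theory. Commun. Math. Phys. 258 (2005),
203--221.

\bibitem{Con} A. Connes. On the spatial theory of von Neumann algebras.
J. Funct. Anal. 35 (1980), 153--164.

\bibitem{DFK} C. D'Antoni, K. Fredenhagen, S. K\"oster. Implementation of
conformal covariance by diffeomorphism symmetry. Lett. Math. Phys. 67
(2004), 239--247.

\bibitem{Dop} S. Doplicher. Local aspects of superselection rules. Commun.
Math. Phys. 85 (1982), 73--86.

\bibitem{GLW} D. Guido, R. Longo, H.-W. Wiesbrock. Extensions of conformal
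nets and superselection structures. Commun. Math. Phys. 192 (1998),
217--244.

\bibitem{Hen} A. Henriques. Loop groups and diffeomorphism groups of the
circle as colimits. Commun. Math. Phys. 366 (2019), 537--565.

\bibitem{HT1} A. Henriques, J. Tener. Every conformal net has an associated
unitary VOA. arXiv:2507.20735.

\bibitem{HT2} A. Henriques, J. Tener. A genus zero functorial CFT associated
to the vacuum sector of a conformal net. arXiv:2608.24437.

\bibitem{IKT} H. Inci, T. Kappeler, P. Topalov. On the regularity of the
composition of diffeomorphisms. Mem. Amer. Math. Soc. 226 (2013).

\bibitem{Kac} V. Kac. \emph{Vertex algebras for beginners}, 2nd edition.
Amer. Math. Soc., 1998.

\bibitem{KL1} Y. Kawahigashi, R. Longo. Classification of two-dimensional
local conformal nets with $c<1$ and 2-cohomology vanishing for tensor
categories. Commun. Math. Phys. 244 (2004), 63--97.

\bibitem{KL2} Y. Kawahigashi, R. Longo. Noncommutative spectral invariants
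and black hole entropy. Commun. Math. Phys. 257 (2005), 193--225.

\bibitem{KLM} Y. Kawahigashi, R. Longo, M. M\"uger. Multi-interval
subfactors and modularity of representations in conformal field theory.
Commun. Math. Phys. 219 (2001), 631--669.

\bibitem{KLLMS} I. H. Kim, X. Li, T.-C. Lin, J. McGreevy, B. Shi. Chiral
Virasoro algebra from a single wavefunction. arXiv:2403.18410.

\bibitem{Kos} H. Kosaki. Extension of Jones' theory on index to arbitrary
factors. J. Funct. Anal. 66 (1986), 123--140.

\bibitem{Lon} R. Longo. Real Hilbert subspaces, modular theory,
$\operatorname{SL}(2,\R)$ and CFT. In: \emph{Von Neumann algebras in Sibiu},
Theta, 2008, 33--91.

\bibitem{MTW} V. Morinelli, Y. Tanimoto, M. Weiner. Conformal covariance and
the split property. Commun. Math. Phys. 357 (2018), 379--406.

\bibitem{SW} B. Schroer, H.-W. Wiesbrock. Modular theory and geometry. Rev.
Math. Phys. 12 (2000), 139--158.

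\end{thebibliography}

\end{document}
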